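\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{teoA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ass}[prop]{Assumption}
\newtheorem*{notation}{Notation}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\mc}{\mathcal}
\newcommand{\X}{\mathfrak X}
\newcommand{\rb}{\bar\rho}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}

\title[The infinite fern in a single weight]{The infinite fern in a single weight for cuspforms over PEL type Shimura varieties}
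\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p>2$ be a prime and let $\mc E$ be the cuspidal eigenvariety of a Hilbert--Siegel or unitary Shimura variety with good reduction and dense ordinary locus. The fiber of $\mc E$ over a weight is a discrete set. We prove that, for almost every weight, the Galois representations attached to this set have Zariski closure of dimension at least $N$ inside every irreducible component of the big Hecke algebra, where $N$ is the number of positive roots of the group. This is the expected dimension of the whole locus with prescribed Hodge--Tate--Sen weights. Nothing is assumed on the residual representation. The proof compares an archimedean and a $p$-adic estimate for a determinant of Hecke eigenvalues.
\end{abstract}

\maketitle

\section*{Introduction}
This paper is about the question of how much of a Galois deformation space can be reached by $p$-adic eigenforms of finite slope. Eigenvarieties are used to carry information from one Galois representation to another by analytic continuation, so their reach is measured by the Zariski closure of the representations that they produce.

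The first answer was given for $\GL_{2/\Q}$ by Gouv\^ea and Mazur \cite{GM}. Two Coleman families pass through a typical classical form, and by repeatedly switching from one to the other they obtained a Zariski dense subset of the deformation space, the \emph{infinite fern}. Chenevier \cite{Ch11} treated Hilbert modular forms and unitary groups in three variables. Unitary groups of any rank were treated by Hellmann, Margerin, and Schraen \cite{HMS} under Taylor--Wiles hypotheses, and by Hernandez and Schraen \cite{HeS} without them. These proofs add up the tangent spaces of the families through a classical point, so they need the weight to vary. There are also density theorems with fixed regular Hodge--Tate weights, due to Hellmann and Schraen \cite{HS} and to Emerton and Pa\v{s}k\=unas \cite{EP}. They use de Rham representations whose ramification at $p$ is unbounded.

Here we fix the weight character completely, including its part of finite order. What is left of the eigenvariety is a discrete countable set, only finitely many of whose points are classical, and there are no tangent vectors to add up. The corresponding Galois representations all have the same Sen polynomial. We show that, for almost every weight, their Zariski closure is as large as this constraint is expected to allow.

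Our setting is that of the cuspidal eigenvariety $\mc E\to\mc W$ constructed by Brasca \cite{Bra}, following Andreatta, Iovita, and Pilloni \cite{AIP}. Let $G$ be the symplectic or unitary group over $\Q$ of a PEL datum as in Assumption~\ref{ass} below. We write $r$ for the rank of $G_{\C}$, which is the dimension of $\mc W$, and $N$ for the number of its positive roots. We fix a connected component $\mc W^\circ$ of $\mc W$ and a residual representation $\rb$ that occurs on $\mc E$ above $\mc W^\circ$. Let $\X$ be the rigid generic fiber of the corresponding big Hecke algebra. It is a closed subspace of the pseudodeformation space of $\rb$. For $\kappa\in\mc W^\circ$, let $\mc F_\kappa\subset\X$ be the set of points given by the finite slope cuspidal eigenforms of weight $\kappa$.

\begin{teoA}
Let $Z$ be any irreducible component of $\X$ and let $L$ be any finite extension of the coefficient field. For all $\kappa\in\mc W^\circ(L)$ outside a set of Haar measure zero, the Zariski closure of $\mc F_\kappa\cap Z$ has dimension at least $N$. The same holds for almost all $\kappa$ in the $p$-adic closure of the algebraic weights of $\mc W^\circ$.
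\end{teoA}

Zariski closures are taken in the rigid analytic sense, which gives a stronger statement than closure in the spectrum of the Hecke algebra. For Siegel forms of genus $g$, the eigenvariety has dimension $g$, while a typical fiber has a closure of dimension at least $g^2$.

The dimension of $Z$ is expected to be $N+r$. Our estimates give $\dim Z\geq N+r$ along the way (Proposition~\ref{prop: dim}), so equality holds for instance when the polarized deformation problem is unobstructed. We refer to \cite{HeS} and \cite{NT} for much more general results on this dimension. When equality holds, Theorem~A is optimal.

\begin{corB}
Suppose that $\rb$ is absolutely irreducible and that $\dim Z=N+r$. Let $Z_\kappa\subset Z$ be the locus where the Sen polynomials above $p$ are those prescribed by $\kappa$. For almost all $\kappa$, in either sense of Theorem~A, the space $Z_\kappa$ has dimension $N$ and the finite slope cuspforms of weight $\kappa$ are Zariski dense in at least one of its $N$-dimensional irreducible components.
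\end{corB}

The proof uses no trianguline deformation theory. We study determinants $\det(h_i(x_j))$, where the $h_i$ are Hecke operators and the $x_j$ are about $k^N$ eigenforms of one weight. In a classical weight of size $k$, such a determinant is an algebraic number that can be made nonzero and of small height, so its $p$-adic valuation is $O(k^{N+1}\log k)$. If the $x_j$ lie on an analytic set of dimension $N-1$, the valuation is at least of order $k^{N+1+1/(N-1)}$. The eigenvariety lets us carry the first estimate from the classical weights to almost all weights, where it contradicts the second.

The paper is organized as follows. In Section~\ref{sec: setup} we state the known results that we use. In Section~\ref{sec: basic} we show that every component of $\X$ contains many classical points. We restrict forms to a neighborhood of the basic locus, an idea that goes back to Serre and Ghitza \cite{Ghi}, and we multiply them by forms that almost commute with the Hecke operators, as Scholze does with his fake Hasse invariants \cite{Sch}. Lemma~\ref{lemma: cpt class} is an analogue of a result of Pan \cite{Pan}. Section~\ref{sec: det} contains the two estimates. The first rests on Brumley's work on effective multiplicity one \cite{Bru}. The second is the determinant method of Bombieri and Pila \cite{BoPi}, in the $p$-adic form introduced by Heath-Brown \cite{HB}. A different way of bounding the dimension of a Hecke algebra by counting forms is the nilpotence method of Bella\"iche and Medvedovsky \cite{Med}. In Section~\ref{sec: move} we move the weight, and in Section~\ref{sec: proofs} we conclude.

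\subsection*{Open questions}
Our results are incomplete in the following respects.
\begin{itemize}
\item Theorem~A says nothing about a weight given in advance. We do not know whether there are any exceptional weights.
\item We do not know whether Corollary~B holds for every component of $Z_\kappa$.
\item We treat only PEL data whose algebra is a field, because we need the endoscopic classification in Subsection~\ref{subsec: class}.
\end{itemize}

\begin{notation}
We write $v$ for the valuation of $\C_p$ with $v(p)=1$, and we fix an isomorphism $\overline\Q_p\cong\C$. The coefficient field is a sufficiently large finite extension of $\Q_p$, with ring of integers $\mc O$. The letter $k$ denotes a large integer. The letters $c$ and $C$ denote positive constants that are independent of $k$ and may change from line to line.
\end{notation}

\section{The eigenvariety and its Galois representations}\label{sec: setup}
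Let $F_0$ be a totally real field. In case (C) we set $F=F_0$, we take a symplectic $F$-space of dimension $2g$, and we set $m=2g+1$. In case (A) we take a CM extension $F/F_0$ and a hermitian $F$-space of dimension $m$. Let $G$ be the restriction of scalars to $\Q$ of the isometry group. We fix a PEL datum attached to this space and a neat tame level.

\begin{ass}\label{ass}
As in \cite{Bra}, the prime $p>2$ is unramified for the datum, the Shimura variety has dimension $d\geq2$, and its ordinary locus is dense. In case (A), the places of $F_0$ above $p$ split in $F$.
\end{ass}

Let $M$ be the structure group of the Hodge bundle. Geometrically it is a product of general linear groups. Let $T$ be its diagonal torus and $U_M$ its upper unipotent subgroup. Then $\dim T=r$ and $N=d+\dim U_M\geq2$. For an $M$-dominant $\lambda\in X^*(T)$, we write $\omega^\lambda$ for the automorphic bundle and $S_\lambda$ for the space of classical cuspforms of Iwahoric level. We fix a norm $|\cdot|$ on $X^*(T)$.

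We say that $\lambda$ is \emph{regular} if it is the weight of a holomorphic discrete series whose infinitesimal character is that of an algebraic representation with regular highest weight. For Siegel forms this means $k_1>\dots>k_g>g+1$. Let $\lambda_\omega$ be the weight of the determinant of the Hodge bundle. If $\lambda$ is regular and $\lambda'$ is $M$-dominant, then $\lambda+\lambda'+n\lambda_\omega$ is regular for $n\geq C|\lambda'|$.

Let $S$ be the set of places above $p$ and above the primes that are bad for the datum or the level. Let $\HH$ be the $\mc O$-subalgebra of the spherical Hecke algebra of $G$ generated by the coefficients of the Hecke polynomials, of degree $m$, at the finite places $w\notin S$ of $F$. It acts semisimply on $S_\lambda$.

\subsection{The eigenvariety}
The weight space $\mc W$ parametrizes the continuous characters of $T(\Z_p)$. Its connected components are open unit polydiscs of dimension $r$. We write $\mc E_\kappa$ for the set of $\C_p$-points of $\mc E$ above $\kappa$, and $u(x)$ for the eigenvalue at $x$ of the compact operator $\mathrm U$. After multiplying $\mathrm U$ by a fixed power of $p$, we have $v(u(x))\geq0$ for all $x$. The eigenvalues of $\HH$ are also integral. We use the following consequences of \cite[Sections 3--6]{Bra}.
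\begin{enumerate}
\item[(E1)] Over an affinoid of $\mc W$, the points of $\mc E$ where $v(u)$ is at most a given rational number form an affinoid. There are integers $e(x)\geq1$ such that, for $h\in\HH$ and $j\geq1$, the function $\kappa\mapsto\sum_{x\in\mc E_\kappa}e(x)h(x)u(x)^j$ is analytic on $\mc W$.
\item[(E2)] If $\lambda$ is regular, every eigensystem of $\HH$ in $S_\lambda$ comes from a point $x\in\mc E_\lambda$ with $v(u(x))\leq C(1+|\lambda|)$.
\item[(E3)] Given $b$, if $\lambda$ is regular and sufficiently far from all the walls, every $x\in\mc E_\lambda$ with $v(u(x))\leq b$ comes from $S_\lambda$.
\end{enumerate}
The function in (E1) is the trace of $h\mathrm U^j$ on the projective Banach module of families of cuspforms. The bound in (E2) holds because $\mathrm U$ acts on $S_\lambda$ as $p^{O(|\lambda|)}$ times a fixed invertible element of the Iwahori Hecke algebra, and any fixed element of that algebra has eigenvalues of valuation at least $-C(1+|\lambda|)$. Statement (E3) is the classicity theorem (for its cuspidal form see also \cite{BP}). It implies in the usual way that the classical points of regular weight are Zariski dense in $\mc E$.

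\subsection{Classical points}\label{subsec: class}
Let $\lambda$ be regular with $|\lambda|\leq k$, and let $\mc C_\lambda$ be the set of eigensystems of $\HH$ in $S_\lambda$. The following facts are known.
\begin{enumerate}
\item[(C1)] We have $\dim S_\lambda\leq Ck^N$. The set $\mc C_\lambda$, viewed as a set of systems of Hecke polynomials, is stable under $\Gal(\overline\Q/F')$, where $F'$ is the Galois closure of $F$.
\item[(C2)] Each element of $\mc C_\lambda$ transfers to an isobaric sum $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_a$ on $\GL_{m/F}$. The $\Pi_i$ are pairwise distinct, unitary, cuspidal, and conjugate self-dual. The infinitesimal character of $\Pi$ is the one attached to $\lambda$, and it determines $\lambda$. The eigenspace in $S_\lambda$ has dimension at most $C$.
\item[(C3)] There is a semisimple representation $\rho\colon G_{F,S}\to\GL_m(\overline\Q_p)$ whose Frobenius eigenvalues at $w\notin S$ are the roots of the Hecke polynomial, namely $q_w^{(m-1)/2}$ times the Satake parameters of $\Pi_w$. They are Weil numbers of weight $m-1$, and they become algebraic integers after multiplication by $q_w^{Ck}$.
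\item[(C4)] The analytic conductor of $\Pi$ is at most $k^C$.
\end{enumerate}
For (C1), the space $S_\lambda$ is defined over $F'$, and it embeds in the cohomology of a fixed finite complex with coefficients in a local system of rank $O(k^N)$.

Statement (C2) comes from the endoscopic classification \cite{Art,Mok,KMSW}, whose remaining inputs are supplied by \cite{AGIKMS} and \cite{HD}. Regularity excludes a nontrivial Arthur $\mathrm{SL}_2$, so only generic parameters are needed. For these the multiplicities are at most one and the local packets have bounded size. Bernstein's uniform admissibility at the places of $S$ then bounds the eigenspace.

For (C3) see \cite{CH,Car}. The integrality holds because $\rho$ belongs to a compatible system that is crystalline outside $S$, with Hodge--Tate weights $O(k)$.

For (C4) it is enough to bound the arithmetic conductor. For any prime $\ell$, the mod $\ell$ eigensystems of all weights occur in the cohomology with coefficients $\overline\F_\ell$ at one fixed level, so there are finitely many of them. Swan conductors away from $\ell$ depend only on the residual representation. Using two primes $\ell$ and local-global compatibility, we bound all the conductor exponents.

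From now on we identify an eigensystem with its representation $\rho$.

\subsection{The big Hecke algebra}
By \cite{Ch04,Ch14}, the representations in (C3) interpolate to a determinant of dimension $m$ over the reduced eigenvariety. The points above $\mc W^\circ$ with residual representation $\rb$ form an open and closed subspace $\mc E(\rb)$, which we assume to be nonempty.

Let $\mc C(\rb)$ be the set of all $\rho\in\mc C_\lambda$ that lift $\rb$, for all regular $\lambda\in\mc W^\circ$. Let $\TT$ be the image of the pseudodeformation ring of $\rb$ in $\prod_{\rho\in\mc C(\rb)}\overline\Q_p$. It is a reduced, $\mc O$-flat, complete noetherian local ring in which the image of $\HH$ is dense. We set $\X=(\Spf\TT)^{\mathrm{rig}}$. By the density of classical points, the reduced space $\mc E(\rb)$ maps to $\X$. The set $\mc F_\kappa$ is the image of $\mc E_\kappa\cap\mc E(\rb)$.

We choose $w_1,\dots,w_n\in\HH$ generating the maximal ideal of $\TT$. They embed $\X$ as a closed subspace of the open unit polydisc of dimension $n$.

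We regard $\varphi\in\TT$ as a function on the part of $\mc E$ above $\mc W^\circ$, equal to zero outside $\mc E(\rb)$. An affinoid of $\mc E$ carries finitely many residual representations, and $\HH$ is dense in the product of their pseudodeformation rings. Hence, on every affinoid, $\varphi$ is a uniform limit of elements of $\HH$. In the same way $\varphi$ acts, as a limit of elements of $\HH$, on any finite sum of spaces $S_\lambda$ with $\lambda\in\mc W^\circ$ regular.

\begin{lemma}\label{lemma: trace}
For $\varphi\in\TT$ and $j\geq1$, the function $\kappa\mapsto\sum_{x\in\mc E_\kappa}e(x)\varphi(x)u(x)^j$ is analytic on $\mc W^\circ$ and bounded by $1$.
\end{lemma}
\begin{proof}
Fix an affinoid of $\mc W^\circ$ and an integer $b$. Choose $h\in\HH$ congruent to $\varphi$ modulo $p^b$ at all points above this affinoid with $v(u)\leq b$. On the affinoid, the sums for $h$ and $\varphi$ are congruent modulo $p^b$. By (E1), our function is therefore a uniform limit of analytic functions. All the terms of the sum are integral.
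\end{proof}

\section{Modular forms near the basic locus}\label{sec: basic}
\subsection{A norm on modular forms}
Let $W=W(\overline\F_p)$ and let $Y/W$ be the smooth integral model of hyperspecial level. We fix the $p$-divisible group $\mathbb X$, with its additional structures, of a basic point. Let $\Sigma\subset Y(\overline\F_p)$ be the set of points whose $p$-divisible group is isomorphic to $\mathbb X$. Basic points exist by \cite{VW}, and $\Sigma$ is finite by the uniformization theorem of \cite{RZ}. It is stable under the prime-to-$p$ Hecke correspondences. It meets every connected component of $Y$, since $Y$ is a union of copies of a Shimura variety and, at hyperspecial level, the prime-to-$p$ correspondences of the similitude group are transitive on the components of each copy.

Let $J=\Aut(\mathbb X)$, a compact $p$-adic Lie group. Let $\widetilde\Sigma\to\Sigma$ be the $J$-torsor of pairs $(x,\iota)$, where $\iota$ identifies the $p$-divisible group at $x$ with $\mathbb X$. The deformation ring of $\mathbb X$ is $R=W[[y_1,\dots,y_d]]$. In its generic fiber we consider the closed polydisc $D$ where the maximal ideal of $R$ takes values divisible by $p$. Its coordinates are $z_i=y_i/p$. Let $D'\to D$ be the finite \'etale cover classifying Iwahori structures. The group $J$ acts continuously on $D$, on $D'$, and on the bundles $\omega^\lambda$.

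Let $A$ be the direct sum over $\lambda$ of the integral sections of $\omega^\lambda$ on $D$. A trivialization of the Hodge bundle over $R$ gives
\[
A\cong W\langle z_1,\dots,z_d\rangle\otimes_W W[M/U_M].
\]
Thus $A/p$ is a finitely generated graded domain of dimension $d+\dim M/U_M=N+r$. For every $b$, the group $J$ acts on $A/p^b$ through a finite quotient.

Let $f$ be a classical form of weight $\lambda$ and Iwahoric level. By the theorem of Serre and Tate, it gives a $J$-equivariant function
\[
\widetilde\Sigma\to H^0(D',\omega^\lambda),\qquad \xi\mapsto f(\xi).
\]
Let $\|f\|$ be the supremum of the values of all the $f(\xi)$ at integral frames. This is a norm, because $\Sigma$ meets every component of $Y$. A prime-to-$p$ isogeny identifies $p$-divisible groups, so a Hecke operator away from $p$ acts by a formula
\begin{equation}\label{eq: hecke}
(hf)(\xi)=\sum_i f(\xi_i),
\end{equation}
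where $\xi\mapsto\sum_i\xi_i$ is a $J$-equivariant correspondence on $\widetilde\Sigma$ that does not depend on $\lambda$.

\begin{lemma}\label{lemma: cpt class}
There is $c_0>0$ such that $v(w_i(\rho))\geq c_0$ for all $i$ and all $\rho\in\mc C(\rb)$.
\end{lemma}
\begin{proof}
Choose an open normal subgroup $J'\subset J$ that acts trivially modulo $p$ on the integral functions on $D'$ and on the Hodge bundle. For any $\lambda$, the reduction modulo $p$ of a form with $\|f\|\leq1$ is a function on the finite set $\widetilde\Sigma/J'$. Let $I\subset\HH$ be the annihilator of the module of $\mc O/p$-valued functions on this set. It is an ideal of finite index. By \eqref{eq: hecke} we have $\|hf\|\leq|p|\,\|f\|$ for $h\in I$, so $v(h(\rho))\geq1$. There are $a<a'$ with $w_i^a-w_i^{a'}\in I$. Since $v(w_i(\rho))>0$, we get $a\,v(w_i(\rho))\geq1$.
\end{proof}

\subsection{Almost invariant forms}
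We fix an integer $b\geq1$.
\begin{defi}
A classical form $g$ of hyperspecial level, not necessarily cuspidal, is \emph{almost invariant} if there is a homogeneous $s\in(A/p^b)^J$ such that $g(\xi)$ lies in $A$ and reduces to $s$ for all $\xi\in\widetilde\Sigma$. We write $\bar g$ for the image of $s$ in $A/p$.
\end{defi}
Products of almost invariant forms are almost invariant, and so are $W$-linear combinations in a given weight.

\begin{lemma}\label{lemma: inv}
There are almost invariant forms $g_0,g_1,\dots,g_{N+r}$, with weights trivial on the torsion subgroup of $T(\Z_p)$, having the following properties. The weight of $g_0$ is a positive multiple of $\lambda_\omega$ and $\bar g_0\neq0$. The elements $\bar g_1,\dots,\bar g_{N+r}$ are algebraically independent over $\overline\F_p$.
\end{lemma}
\begin{proof}
Since $J$ acts through a finite quotient, $A/p$ is integral over the image of $(A/p^b)^J$. So there are homogeneous invariants $s_1,\dots,s_{N+r}$ whose images in $A/p$ are algebraically independent. Take a generator of $\omega^{\lambda_\omega}$ over $R$, and let $s_0$ be the product of its translates by representatives of the finite quotient. Then $s_0$ is a section over $R$, it is a unit of $A$, and it is invariant modulo $p^b$.

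Let $s$ be a homogeneous invariant. We claim that $ss_0^j$ comes from an almost invariant form for all large $j$. Represent $s$ by $p^{-a}s'$, where $s'$ is a section over $R$. Choosing one $\iota$ for each $x\in\Sigma$, we view $s's_0^j$ as a section on the formal neighborhood of $x$ in $Y$. The line bundle $\omega^{\lambda_\omega}$ is ample on the minimal compactification \cite{Lan}. We apply Serre vanishing to the direct image there of the automorphic bundle having the weight of $s$. For large $j$ we obtain an integral classical form $g'$ that agrees with $s's_0^j$ modulo $\mathfrak m_x^{a+b}$ at every $x\in\Sigma$. The maximal ideal of $R$ maps into $pW\langle z\rangle$, so $p^{-a}g'$ reduces to $ss_0^j$ in $A/p^b$ for the chosen $\iota$. By invariance the same holds for every $\iota$. This proves the claim.

We apply the claim to $1,s_1,\dots,s_{N+r}$, with the same $j$, and we call the first form $g_0$. The reductions of these $N+r+1$ forms generate a field of transcendence degree $N+r$, so we can choose $g_1,\dots,g_{N+r}$ among them. Finally, we raise all the forms to the order of the torsion subgroup of $T(\Z_p)$.
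\end{proof}

\begin{prop}\label{prop: many}
Let $t\in\TT$ be nonzero. For all large $k$, there are at least $ck^{N+r}$ elements $\rho\in\mc C(\rb)$ with $t(\rho)\neq0$ whose weights satisfy $|\lambda|\leq k$. In particular, at least $ck^N$ of them have the same weight.
\end{prop}
\begin{proof}
There are a regular $\lambda_0\in\mc W^\circ$ and $f\in S_{\lambda_0}$ with $\|f\|\leq1$ and $tf\neq0$. Choose $b$ with $|p|^b<\|tf\|$. Let $g$ be an integral linear combination of almost invariant forms of one weight, such that $gf$ has regular weight in $\mc W^\circ$. By \eqref{eq: hecke},
\[
\|h(gf)-g\cdot hf\|\leq|p|^b\qquad\text{for all } h\in\HH.
\]
By continuity the same holds with $t$ in place of $h$.

Suppose that $\bar g\neq0$. Then $g$ has absolute value $1$ at the Gauss point of the space of integral frames over $D$. The supremum norm over $D'$ is attained above this point, so $\|g\cdot tf\|=\|tf\|$. It follows that $t(gf)\neq0$.

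Now take the forms of Lemma~\ref{lemma: inv}, fix a large integer $B$, and consider the $j^{N+r}$ cuspforms
\[
f\,g_0^{Bj}\,g_1^{a_1}\cdots g_{N+r}^{a_{N+r}},\qquad 0\leq a_i<j.
\]
Their weights are regular, lie in $\mc W^\circ$, and have size at most $Cj$. A nontrivial linear combination of those of a given weight can be scaled to the form $gf$ with $\bar g\neq0$, by algebraic independence. So it is not killed by $t$. The ranks of $t$ on the corresponding spaces $S_\lambda$ thus add up to at least $j^{N+r}$.

By (C2) the eigenspaces have bounded dimension, and different weights give different representations. Taking $j=\lfloor k/C\rfloor$ proves the first assertion. The second follows because there are $O(k^r)$ weights.
\end{proof}

\section{Determinants of Hecke eigenvalues}\label{sec: det}
\subsection{The upper bound}
\begin{prop}\label{prop: upper}
Let $\mc C$ be the union of the $\mc C_\lambda$ over some set of regular weights with $|\lambda|\leq k$. If $\rho_1,\dots,\rho_l\in\mc C$ are distinct, there are $h_1,\dots,h_l\in\HH$ such that
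\[
v\bigl(\det(h_i(\rho_j))\bigr)\leq C\,|\mc C|\,k\log k .
\]
\end{prop}
\begin{proof}
Let $\mu=(\mu_w)_{w\notin S}$ run over the families of partitions with at most $m$ parts, almost all empty. We put $\mathrm N\mu=\prod_wq_w^{|\mu_w|}$. Let $s_\mu(\Pi)$ be the product over $w$ of the Schur polynomial $s_{\mu_w}$ evaluated at the Satake parameters of $\Pi_w$. Schur polynomials are integral polynomials in the elementary symmetric functions. Hence there is $h_\mu\in\HH$ with
\[
h_\mu(\rho)=(\mathrm N\mu)^{(m-1)/2}s_\mu(\Pi)
\]
whenever $\Pi$ corresponds to $\rho$. Cauchy's identity gives
\[
L^S(s,\Pi'\times\Pi^\vee)=\sum_\mu s_\mu(\Pi')s_\mu(\Pi^\vee)(\mathrm N\mu)^{-s}.
\]

We first show that the matrix $(h_\mu(\rho))$, with $\rho\in\mc C$ and $\mathrm N\mu\leq k^C$, has rank $|\mc C|$. Let $\Pi$ and $\Pi'$ come from $\mc C$, and let $a$ be the number of cuspidal summands of $\Pi$. By conjugate self-duality, the central characters of all the summands are trivial on $\mathbb R_{>0}$. So the only possible pole of $L^S(s,\Pi'\times\Pi^\vee)$ in $\operatorname{Re}(s)>0$ is at $s=1$. Its order is the number of summands common to $\Pi$ and $\Pi'$. This is $a$ if $\Pi'=\Pi$, and it is at most $a-1$ otherwise, because both have degree $m$.

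For unitary cuspidal representations $\pi\not\cong\pi'$ with this normalization and with analytic conductor at most $Q$, Brumley \cite[Theorems 3 and 5]{Bru} proves that $\operatorname{Res}_{s=1}L(s,\pi\times\pi^\vee)$ and $|L(1,\pi'\times\pi^\vee)|$ are at least $cQ^{-C}$. The Euler factors in $S$ are bounded above and below at $s=1$. By (C4), the number
\[
r_\Pi=\lim_{s\to1}(s-1)^aL^S(s,\Pi\times\Pi^\vee)
\]
therefore satisfies $|r_\Pi|\geq k^{-C}$. On the line $\operatorname{Re}(s)=1/2$, all our $L$-functions are bounded by $(k(1+|s|))^C$, see \cite[Section 1]{Bru}.

Choose a smooth function $\phi$ supported in $[1,2]$ whose Mellin transform satisfies $\hat\phi(1)=1$. The function $\phi_a=(-y\frac{d}{dy}-1)^{a-1}\phi$ has Mellin transform $(s-1)^{a-1}\hat\phi(s)$. Using Mellin inversion and moving the contour to $\operatorname{Re}(s)=1/2$, we find
\[
\sum_\mu s_\mu(\Pi')\,s_\mu(\Pi^\vee)\,\phi_a(\mathrm N\mu/X)=\delta_{\Pi,\Pi'}\,r_\Pi X+O(k^CX^{1/2}).
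\]
By (C1) we have $|\mc C|\leq Ck^{N+r}$. If $X$ is a sufficiently large fixed power of $k$, this matrix in $(\Pi',\Pi)$ is strictly diagonally dominant, hence invertible. It factors through $(s_\mu(\Pi'))_{\mathrm N\mu\leq2X}$, which proves the assertion about the rank.

Let $\Delta$ be a nonzero minor of size $|\mc C|$ of $(h_\mu(\rho))$. Multiply the row of index $\mu$ by $(\mathrm N\mu)^{Ck}$, with $C$ a large integer. This does not change $v(\Delta)$. By (C3), the entries are now algebraic integers whose conjugates are all at most $k^{Ck}$ in absolute value. By (C1), the group $\Gal(\overline\Q/F')$ permutes the columns. So $\Delta^2$ is a nonzero integer of the fixed field $F'$, and its conjugates are bounded by $(|\mc C|!\,k^{Ck|\mc C|})^2$. Taking its norm to $\Q$, we obtain $v(\Delta)\leq C|\mc C|k\log k$.

Finally, expand $\Delta$ along the columns $\rho_1,\dots,\rho_l$. All the entries are $p$-integral, so some minor of size $l$ in these columns has valuation at most $v(\Delta)$.
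\end{proof}

\subsection{The lower bound}
\begin{prop}\label{prop: lower}
Let $V$ be a closed analytic subset of $\X$, defined over a finite extension of the coefficient field, of dimension at most $\delta$, where $\delta\geq1$. Let $\eta>0$. There is $c>0$ such that, for all large $l$,
\[
v\bigl(\det(\varphi_i(x_j))\bigr)\geq c\,l^{1+1/\delta}
\]
whenever $\varphi_1,\dots,\varphi_l\in\TT$ and $x_1,\dots,x_l\in V$ satisfy $v(w_i(x_j))\geq\eta$ for all $i$ and $j$.
\end{prop}
\begin{proof}
We view $V$ in the open unit polydisc and lift the $\varphi_i$ to $\mc O[[w_1,\dots,w_n]]$. Let $L$ be a finite field of definition containing an element $\pi$ with $0<v(\pi)\leq\eta/2$, and put $\zeta_i=w_i/\pi$. Let $B$ be the image of $\mc O_L\langle\zeta_1,\dots,\zeta_n\rangle$ in the ring of functions of the affinoid $V\cap\{|\zeta_i|\leq1\}$. It is flat over $\mc O_L$, so its special fiber $\bar B$ has dimension at most $\delta$. Therefore
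\[
\dim\bar B/(\zeta)^a\leq Ca^\delta\qquad\text{for all } a\geq1.
\]
Choose monomials $b_1,b_2,\dots$ in the $\zeta_i$, of nondecreasing degree, so that for every $a$ those of degree less than $a$ form a basis of $\bar B/(\zeta)^a$. Then $\deg b_i\geq(i/C)^{1/\delta}-1$. By Nakayama's lemma, the $b_i$ of degree less than $a$ span $B/(\zeta)^a$ over $\mc O_L$.

At each $x_j$ we have $v(\zeta_i)\geq\eta/2$. Up to an error of valuation at least $a\eta/2$, our determinant is thus an integral linear combination of determinants of $l$ distinct monomials $b_i$ evaluated at the $x_j$. Each of these has valuation at least
\[
\frac\eta2\sum_{i=1}^l\bigl((i/C)^{1/\delta}-1\bigr).
\]
We conclude by letting $a\to\infty$.
\end{proof}

\section{Moving the weight}\label{sec: move}
\subsection{A mean value inequality}
Let $\Lambda\subset X^*(T)$ be the lattice of weights that are trivial on the torsion subgroup of $T(\Z_p)$. Its closure $\Omega$ in $\mc W(\C_p)$ is a compact group isomorphic to $\Z_p^r$, and we give it the Haar probability measure. The algebraic weights of $\mc W^\circ$ form a coset $\lambda_0+\Lambda$, whose closure is $\lambda_0\Omega$.

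\begin{lemma}\label{lemma: mean}
Let $\kappa_0,\kappa_1\in\mc W^\circ(\C_p)$. There is $C=C(\kappa_0,\kappa_1)$ such that
\[
\int_\Omega v(f(\kappa_1\tau))\,d\tau\leq C\,v(f(\kappa))
\]
for all $\kappa\in\kappa_0\Omega$ and all analytic functions $f$ on $\mc W^\circ$ bounded by $1$.
\end{lemma}
\begin{proof}
We begin with $\varphi\in\mc O_{\C_p}\langle z_1,\dots,z_r\rangle$ and $b\in(p\mc O_{\C_p})^r$. We claim that
\begin{equation}\label{eq: mean}
\int_{(p\Z_p)^r}v(\varphi(z))\,dz\leq2^r\,v(\varphi(b)),
\end{equation}
where $dz$ has total mass $1$. Treating one variable at a time, we may assume that $r=1$. By Weierstrass preparation, it is enough to consider integral constants and the functions $z-a$ with $|a|\leq1$. If $v(a)<1$, then $v(z-a)=v(b-a)$ on $p\Z_p$. If $v(a)\geq1$, the mean of $v(z-a)$ is at most $1+1/(p-1)$, while $v(b-a)\geq1$. This proves the claim.

Let $\lambda_1,\dots,\lambda_r$ be a basis of $\Lambda$. For a large integer $a$, the map $\epsilon(z)=\prod_i\lambda_i^{p^az_i}$ identifies the closed unit polydisc with a neighborhood of the trivial character in $\mc W$. It sends $(p\Z_p)^r$ onto an open subgroup of $\Omega$. It is therefore enough to bound the mean of $v(f(\kappa'\epsilon(z)))$ for finitely many $\kappa'\in\kappa_1\Omega$.

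Both $\kappa_0\Omega$ and $\kappa_1\Omega$ lie in a closed polydisc of radius $p^{-\eta}<1$ in $\mc W^\circ$. For $\theta>0$, let $\gamma(\theta)$ be the Gauss valuation of $f$ on the polydisc with center $\kappa'$ and radius $p^{-\theta}$. The function $\gamma$ is concave and nonnegative, and $\gamma(\eta)\leq v(f(\kappa))$. So
\[
\gamma(\theta)\leq(\theta/\eta)\,v(f(\kappa))\qquad\text{for }\theta\geq\eta.
\]
For a fixed large rational $\theta$, this polydisc is contained in $\kappa'\epsilon((p\mc O_{\C_p})^r)$. Thus $v(f(\kappa'\epsilon(b)))\leq Cv(f(\kappa))$ for some $b\in(p\mc O_{\C_p})^r$, and \eqref{eq: mean} applies.
\end{proof}

\subsection{Tuples of eigenforms}
Points of $\mc E$ cannot in general be followed from one weight to another. We work instead with a minimum over all tuples of points in a fiber.

\begin{defi}
For $t\in\TT$ and $\Delta\in\TT^{\otimes l}$, we define $\Psi=\Psi_{t,\Delta}\colon\mc W^\circ(\C_p)\to[0,\infty]$ by
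\[
\Psi(\kappa)=\inf\Bigl\{v(\Delta(x_1,\dots,x_l))+\sum_{i=1}^lv(u(x_i))\ :\ x_i\in\mc E_\kappa,\ t(x_i)\neq0\Bigr\}.
\]
\end{defi}

\begin{prop}\label{prop: psi}
The function $\Psi$ is upper semicontinuous. With the constant of Lemma~\ref{lemma: mean}, which does not depend on $t$, $l$, or $\Delta$, we have
\[
\int_\Omega\Psi(\kappa_1\tau)\,d\tau\leq C(\kappa_0,\kappa_1)\,\Psi(\kappa)\qquad\text{for all }\kappa\in\kappa_0\Omega.
\]
\end{prop}
\begin{proof}
For $\underline x\in\mc E_\kappa^l$ we put
\[
e(\underline x)=\prod_ie(x_i),\qquad t(\underline x)=\prod_it(x_i),\qquad\beta(\underline x)=\Delta(\underline x)\prod_iu(x_i).
\]
For $a,j\geq1$ we set
\[
f_{a,j}(\kappa)=\sum_{\underline x\in\mc E_\kappa^l}e(\underline x)\,t(\underline x)^a\,\beta(\underline x)^j.
\]
Writing $\Delta^j$ as a sum of pure tensors, we see that $f_{a,j}$ is a sum of products of functions as in Lemma~\ref{lemma: trace}. So it is analytic and bounded by $1$. We claim that
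\begin{equation}\label{eq: inf}
\Psi(\kappa)=\inf_{a,j}\frac{v(f_{a,j}(\kappa))}{j}.
\end{equation}

Every term of $f_{a,j}(\kappa)$ has valuation at least $j\Psi(\kappa)$, which gives one inequality. For the other we may assume that $\Psi(\kappa)$ is finite. The values $\beta(\underline x)$ tend to zero by (E1). Hence $\Psi(\kappa)=v(\beta_0)$ for a value $\beta_0$ that is taken on a finite nonempty set of tuples with $t(\underline x)\neq0$. The $e(\underline x)$ are positive integers, so by Vandermonde there is $a\geq1$ such that the sum of $e(\underline x)t(\underline x)^a$ over this set is nonzero. For this $a$, the meromorphic function
\[
\sum_{j\geq1}f_{a,j}(\kappa)X^j=\sum_{\underline x}e(\underline x)\,t(\underline x)^a\,\frac{\beta(\underline x)X}{1-\beta(\underline x)X}
\]
has a pole at $X=1/\beta_0$. The radius of convergence of the series is thus at most $|\beta_0|^{-1}$, which means that $\liminf_jv(f_{a,j}(\kappa))/j\leq v(\beta_0)$. This proves \eqref{eq: inf}.

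By \eqref{eq: inf}, $\Psi$ is an infimum of continuous functions, so it is upper semicontinuous. For all $a$ and $j$, Lemma~\ref{lemma: mean} gives
\[
\int_\Omega\Psi(\kappa_1\tau)\,d\tau\leq\frac1j\int_\Omega v(f_{a,j}(\kappa_1\tau))\,d\tau\leq C(\kappa_0,\kappa_1)\,\frac{v(f_{a,j}(\kappa))}{j}.
\]
We take the infimum over $a$ and $j$.
\end{proof}

As a first application, we extend Lemma~\ref{lemma: cpt class} to all the points of a fiber.

\begin{coro}\label{coro: cpt}
For every $\kappa\in\mc W^\circ(\C_p)$ there is $\eta>0$ such that $v(w_i(x))\geq\eta$ for all $i$ and all $x\in\mc E_\kappa\cap\mc E(\rb)$.
\end{coro}
\begin{proof}
Take $l=1$, $t=1\in\TT$, and $\Delta=w_i^a$. Let $\lambda\in\mc W^\circ$ be regular and sufficiently far from the walls, in terms of $a$. By (E3), a point of $\mc E(\rb)$ above $\lambda$ either has $v(u)\geq ac_0$ or is classical. In the second case $v(w_i^a)\geq ac_0$ by Lemma~\ref{lemma: cpt class}. Hence $\Psi(\lambda)\geq ac_0$.

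Such weights are dense in $\lambda_0\Omega$, so $\Psi\geq ac_0$ on $\lambda_0\Omega$ by upper semicontinuity. For $x\in\mc E_\kappa\cap\mc E(\rb)$, Proposition~\ref{prop: psi} now gives
\[
ac_0\leq C(\kappa,\lambda_0)\,\Psi(\kappa)\leq C(\kappa,\lambda_0)\bigl(a\,v(w_i(x))+v(u(x))\bigr).
\]
We divide by $a$ and let $a\to\infty$.
\end{proof}

\section{Density results}\label{sec: proofs}
Let $Z$ be an irreducible component of $\X$. It corresponds to a minimal prime of $\TT$. We choose $t\in\TT$ outside this prime and inside all the other minimal primes. Every point of $\X$ where $t\neq0$ then lies on $Z$.

\subsection{The closure of a fiber}
\begin{proof}[Proof of Theorem~A]
By Proposition~\ref{prop: many}, for every large $k$ there is a regular weight $\lambda^{(k)}\in\lambda_0\Omega$, of size at most $k$, with distinct $\rho_1,\dots,\rho_l\in\mc C_{\lambda^{(k)}}$ such that $t(\rho_j)\neq0$ and $ck^N\leq l\leq Ck^N$. Let $h_1,\dots,h_l$ be given by Proposition~\ref{prop: upper} for $\mc C=\mc C_{\lambda^{(k)}}$. Let $\Delta_k\in\TT^{\otimes l}$ be the tensor
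\[
\Delta_k(x_1,\dots,x_l)=\det(h_i(x_j)),
\]
and put $\Psi_k=\Psi_{t,\Delta_k}$. We lift the $\rho_j$ to points of $\mc E$ as in (E2). Using (C1), we obtain
\[
\Psi_k(\lambda^{(k)})\leq Ck^{N+1}\log k+Clk\leq Ck^{N+1}\log k.
\]

Fix $\kappa_1\in\mc W^\circ(\overline\Q_p)$. We apply Proposition~\ref{prop: psi} with $\kappa_0=\lambda_0$. Its constant is independent of $k$, so
\[
\int_\Omega\Psi_k(\kappa_1\tau)\,d\tau\leq Ck^{N+1}\log k.
\]
By Fatou's lemma, almost every $\kappa\in\kappa_1\Omega$ satisfies
\begin{equation}\label{eq: good}
\liminf_{k\to\infty}\frac{\Psi_k(\kappa)}{k^{N+1}\log k}<\infty.
\end{equation}
This applies in particular to the coset $\lambda_0\Omega$. Condition \eqref{eq: good} defines a Borel set, and $\mc W^\circ(L)$ is a union of cosets of $\Omega$. By Fubini's theorem, \eqref{eq: good} also holds for almost every $\kappa\in\mc W^\circ(L)$.

Suppose now that the Zariski closure $V$ of $\mc F_\kappa\cap Z$ has dimension at most $N-1$. Every tuple in the definition of $\Psi_k(\kappa)$ maps to $V^l$. By Corollary~\ref{coro: cpt}, we may apply Proposition~\ref{prop: lower} with $\delta=N-1$ and with $\eta$ independent of $k$. Since $v(u)\geq0$, we get
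\[
\Psi_k(\kappa)\geq c\,l^{N/(N-1)}\geq c\,k^{N+1+\frac1{N-1}}
\]
for all large $k$. Such a $\kappa$ does not satisfy \eqref{eq: good}, and the theorem follows.
\end{proof}

\subsection{The locus with fixed Sen weights}
\begin{prop}\label{prop: dim}
We have $\dim Z\geq N+r$.
\end{prop}
\begin{proof}
Put $\nu=N+r$. Proposition~\ref{prop: many} gives $l\geq ck^\nu$ classical points of $Z$ with weights of size at most $k$. We apply Proposition~\ref{prop: upper} to the union of the $\mc C_\lambda$ over all regular weights with $|\lambda|\leq k$. It gives a determinant of size $l$ at these points whose valuation is at most $Ck^{\nu+1}\log k$. If $\dim Z\leq\nu-1$, then Lemma~\ref{lemma: cpt class} and Proposition~\ref{prop: lower} show that this valuation is at least $ck^{\nu+1+1/(\nu-1)}$. This is impossible for large $k$.
\end{proof}

\begin{proof}[Proof of Corollary~B]
Since $\rb$ is absolutely irreducible, $Z$ carries a family of Galois representations. The coefficients of its Sen polynomials define an analytic map $\sigma$ from $Z$ to an affine space. At the classical points, the Sen weights are given by the infinitesimal character. By Zariski density, $\sigma$ is therefore constant on $\mc F_\kappa\cap Z$, with value $\sigma_{\mc W}(\kappa)$. Here $\sigma_{\mc W}$ is the analytic map with discrete fibers that interpolates the infinitesimal character. By definition $Z_\kappa=\sigma^{-1}(\sigma_{\mc W}(\kappa))$.

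Let $Z'\subset Z$ be the closed analytic subset where the fibers of $\sigma$ have local dimension greater than $N$. As $\dim Z=N+r$, the map $\sigma$ has generic rank less than $r$ on every irreducible component of $Z'$, hence on every irreducible analytic subset of $Z'$. We stratify $Z'$ by smooth subspaces on which the rank is constant. The constant rank theorem shows that $\sigma(Z'(\overline\Q_p))$ lies in a countable union of locally closed analytic sets of dimension less than $r$. The inverse image of this union under $\sigma_{\mc W}$ has measure zero both in $\mc W^\circ(L)$ and in $\lambda_0\Omega$.

Thus $\dim Z_\kappa\leq N$ for almost all $\kappa$. By Theorem~A, for almost all $\kappa$ the closure of $\mc F_\kappa\cap Z$, which lies in $Z_\kappa$, has an irreducible component of dimension at least $N$. When both statements hold, this is an irreducible component of $Z_\kappa$ of dimension $N$.
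\end{proof}

\begin{thebibliography}{99}
\bibitem{AIP} F. Andreatta, A. Iovita, and V. Pilloni, \emph{$p$-adic families of Siegel modular cuspforms}, Ann. of Math. 181 (2015).
\bibitem{Art} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloquium Publications 61, 2013.
\bibitem{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, preprint.
\bibitem{BoPi} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).
\bibitem{BP} G. Boxer and V. Pilloni, \emph{Higher Coleman theory}, preprint, 2021.
\bibitem{Bra} R. Brasca, \emph{Eigenvarieties for cuspforms over PEL type Shimura varieties with dense ordinary locus}, Canad. J. Math. 68 (2016).
\bibitem{Bru} F. Brumley, \emph{Effective multiplicity one on $\mathrm{GL}_n$ and narrow zero-free regions for Rankin--Selberg $L$-functions}, Amer. J. Math. 128 (2006), arXiv:math/0306052.
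\bibitem{Car} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem{Ch04} G. Chenevier, \emph{Familles $p$-adiques de formes automorphes pour $\mathrm{GL}_n$}, J. Reine Angew. Math. 570 (2004).
\bibitem{Ch11} G. Chenevier, \emph{On the infinite fern of Galois representations of unitary type}, arXiv:0911.5726.
\bibitem{Ch14} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, in Automorphic forms and Galois representations, vol. 1, Cambridge University Press, 2014.
\bibitem{CH} G. Chenevier and M. Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. 1 (2013).
\bibitem{EP} M. Emerton and V. Pa\v{s}k\=unas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'Ec. polytech. Math. 7 (2020).
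\bibitem{Ghi} A. Ghitza, \emph{Hecke eigenvalues of Siegel modular forms (mod $p$) and of algebraic modular forms}, J. Number Theory 106 (2004).
\bibitem{GM} F. Gouv\^ea and B. Mazur, \emph{On the density of modular representations}, in Computational perspectives on number theory, AMS, 1998.
\bibitem{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem{HB} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. 155 (2002).
\bibitem{HMS} E. Hellmann, C. M. Margerin, and B. Schraen, \emph{Density of automorphic points in deformation rings of polarized global Galois representations}, arXiv:1811.09116.
\bibitem{HS} E. Hellmann and B. Schraen, \emph{Density of potentially crystalline representations of fixed weight}, arXiv:1311.3249.
\bibitem{HeS} V. Hernandez and B. Schraen, \emph{The infinite fern in higher dimensions}, arXiv:2210.10564.
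\bibitem{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin, and P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, preprint, 2014.
\bibitem{Lan} K.-W. Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton University Press, 2013.
\bibitem{Med} A. Medvedovsky, \emph{Nilpotence order growth of recursion operators in characteristic $p$}, Algebra Number Theory 12 (2018).
\bibitem{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem{NT} J. Newton and J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem{Pan} L. Pan, \emph{A note on some $p$-adic analytic Hecke actions}, preprint, 2020.
\bibitem{RZ} M. Rapoport and T. Zink, \emph{Period spaces for $p$-divisible groups}, Annals of Mathematics Studies 141, 1996.
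\bibitem{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem{VW} E. Viehmann and T. Wedhorn, \emph{Ekedahl--Oort and Newton strata for Shimura varieties of PEL type}, Math. Ann. 356 (2013).
\end{thebibliography}
\end{document}
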